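# On the diameter of Hanoi graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Hanoi graph $H_p^n$ records the configurations and legal moves of the Tower of Hanoi puzzle with $n$ discs and $p$ pegs. Eppstein, Frishberg, and Maxwell recently determined the order of its expansion and treewidth, and noted that its diameter is unknown for $p\ge4$. We show that for fixed $p\ge4$ and large $n$ the diameter is $(3/2+O(1/p))F_p(n)$, where $F_p(n)$ is the length of the Frame–Stewart solution of the classical puzzle. The same estimate holds for the distance between almost all pairs of configurations, and for the number of moves needed to solve the puzzle from the worst position. For every $p\ge4$, almost every position is harder to solve than the classical one by a constant factor. This proves a conjecture of Korf and Felner for all but finitely many $n$.

## 1 Introduction

### 1.1 Background and motivation

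The *Tower of Hanoi* is played with $n$ discs of different sizes on $p\ge3$ pegs. A move takes the top disc of one peg to another peg that holds no smaller disc. The configurations and moves form the *Hanoi graph* $H_p^n$. A configuration is *perfect* if all discs lie on one peg. Three distances measure the difficulty of the puzzle:

- the distance $T_p(n)$ between two perfect configurations;
- the eccentricity $\operatorname{ecc}(H_p^n)$ of a perfect configuration, which is the number of moves needed to solve the puzzle from the worst position;
- the diameter $\operatorname{diam}(H_p^n)$.

For $p=3$ all three equal $2^n-1$, and the average distance is asymptotically $\frac{466}{885}2^n$ [10, 11]. For $p\ge4$, the *Frame–Stewart algorithm* [6, 15] shows that $T_p(n)\le F_p(n)$, where $F_p(n)$ is defined in Section 2.2. Bousch [2] proved equality for $p=4$.

Much less is known about the other two distances. Computer search shows that $\operatorname{ecc}(H_4^{15})=130$, although $F_4(15)=129$. Korf and Felner [14] found such an excess again for $n=20,21,22$, and conjectured that $\operatorname{ecc}(H_4^n)>F_4(n)$ for all $n\ge20$ (see also [10]). Korf [13] computed the diameter of $H_4^n$ for $n\le18$, and Berend and Sapir [1] identified the farthest pairs in the cyclic variant of the puzzle. Eppstein, Frishberg, and Maxwell [4, 5] determined the order of the treewidth and expansion of $H_p^n$. Both of their papers point out that the diameter is unknown for $p\ge4$.

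### 1.2 Earlier lower bounds

Szegedy [16] proposed bounding the length of any walk that moves every disc, whatever its endpoints. Chen and Shen [3] sharpened his argument, and Grosu [9] improved it again using Bousch's work. These bounds determine the growth of the logarithm of the diameter (see [8]). For $p\ge5$ they fall short of $F_p(n)$ by a factor of order $(\log F_p(n))^{p-4}$. We know of no earlier proof, for any $p$, that the diameter exceeds $F_p(n)$ for infinitely many $n$.

### 1.3 Our contribution

We determine the diameter and the eccentricity up to a factor $1+O(1/p)$. "Almost all" means all but a fraction that tends to zero as $n\to\infty$.

**Theorem 1.1.** *For fixed $p\ge4$,*
$$\frac32-\frac2{p+1}-o(1)\ \le\ \frac{\operatorname{diam}(H_p^n)}{F_p(n)}\ \le\ \frac32+\frac3p+o(1).$$
*The lower bound holds for the distance between almost all pairs of configurations.*

**Theorem 1.2.** *For fixed $p\ge4$,*
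$$\max\left\{\frac54-\frac1{p+1},\ \frac32-\frac6{p-1}\right\}-o(1)\ \le\ \frac{\operatorname{ecc}(H_p^n)}{F_p(n)}\ \le\ \frac32+\frac{3}{2(p-1)^2}+o(1).$$
*The lower bound holds for the distance from almost all configurations to a given perfect configuration.*

The lower bound in Theorem 1.2 is at least $1.05-o(1)$, which gives the following.

**Corollary 1.3.** *For every $p\ge4$ and all sufficiently large $n$, we have $\operatorname{ecc}(H_p^n)>1.04\,F_p(n)\ge1.04\,T_p(n)$. In particular, the Korf–Felner conjecture holds for all but finitely many $n$.*

Here is the source of the constant $3/2$. The Frame–Stewart algorithm hides the small discs on a spare peg, moves the large discs, and then brings the small discs back. Each of the two transfers of the small discs costs about $F_p(n)/2$. A random configuration has large discs on every peg, so one hiding place is not enough, and changing it costs a third transfer.

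Our main work is to show that every short walk has essentially this structure. One ingredient is the estimate $T_p(n)\sim F_p(n)$, which we prove in Section 6 to keep the paper self-contained. Our lower bounds exceed $F_p(n)$, so they would not follow even from the exact optimality of the Frame–Stewart algorithm.

We do not determine the exact constant for a fixed $p$, and we do not make the threshold in Corollary 1.3 explicit.

## 2 Preliminaries

### 2.1 Hanoi graphs

Number the discs $1,\dots,n$ by increasing size. A move from peg $a$ to peg $b$ *uses* $a$ and $b$. It is legal exactly when no smaller disc is on either peg. We use three standard observations.

1. Deleting any set of discs, together with their moves, leaves a legal walk. Conversely, the smallest discs can move without regard to the larger ones.
2. If a disc stays on peg $c$ throughout a walk, then no larger disc uses $c$.
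3. (*Reflection.*) Suppose a walk starts with $k$ discs, all on peg $a$. Suppose it either moves the largest of them, say first to $b$, or reaches a configuration in which $a$ and another peg $b$ are both empty. Then its length is at least $T_p(k)/2$. To see this, stop at that event and retrace the earlier moves backwards with $a$ and $b$ interchanged.

Given a set $D$ of discs and $r\ge2$, the *$(D,r)$-cut* of a walk divides it greedily into maximal *pieces* in which the moves of $D$ use at most $r$ pegs. In any two consecutive pieces together, the moves of $D$ use more than $r$ pegs.

### 2.2 Frame–Stewart numbers

Let $\nabla_p i$ be the largest $k$ with $\binom{k+p-3}{p-2}\le i$. Exactly $\binom{k+p-3}{p-3}$ integers $i\ge0$ have $\nabla_pi=k$. The Frame–Stewart numbers are [9, 12]
$$F_p(n)=\sum_{i=0}^{n-1}2^{\nabla_p i}.$$

From now on $p\ge4$ is fixed, $n$ is large, and logarithms are to base 2. Put
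$$m=\nabla_pn,\qquad B=\binom{m+p-3}{p-3},\qquad F=F_p(n),\qquad \kappa=\frac1{p-1}.$$
The *depth* of disc $i$ is $(n-i)/B$, so deeper discs are smaller. The *mass* of a set of discs is its cardinality divided by $B$. The *cost* of a walk is its length divided by $F$.

Write $n=\binom{m+p-3}{p-2}+\theta B$ with $0\le\theta<1$. Summing the formula above gives $F=(1+\theta+O(1/m))2^mB$. Let $\psi$ interpolate linearly between the values $\psi(j)=2^j$, $j\in\mathbb Z$, and put $\varphi(x)=\psi(\theta-x)/\psi(\theta)$. The same summation gives
$$F_p(\lfloor n-xB\rfloor)=(1+o(1))\,\varphi(x)F\qquad\text{uniformly for }0\le x\le2\log^2m. \tag{1}$$
The function $\varphi$ is a convex decreasing bijection from $\mathbb R$ to $(0,\infty)$. Directly from its definition,
$$\varphi(0)=1,\qquad\varphi(x+1)=\tfrac12\varphi(x),\qquad\varphi(x-s)\le(1+s)\varphi(x)\quad(0\le s\le1). \tag{2}$$

### 2.3 Two known bounds

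**Lemma 2.1** ([3, 9, 16]). *For fixed $r\ge3$, a walk on $r$ pegs that moves $k\ge1$ distinct discs has length at least $2^{\nabla_r(k-1)-O(1)}$.*

Thus a walk of length at most $2^\ell$ that uses $r$ pegs moves at most $(\ell+O(1))^{r-2}/(r-2)!$ discs. This also holds for $r=2$, where only one disc can move.

**Lemma 2.2.** *For $r\ge3$, the diameter of $H_r^k$ is at most $2kF_r(k)\le2k^22^{\nabla_rk}$.*

*Proof.* For $j=1,\dots,k-1$, transfer the tower of the $j$ smallest discs to the peg of disc $j+1$. Do this from both configurations, and join the two resulting perfect configurations. ∎

Call all but the $\lceil Bm^{1/3}\rceil$ largest discs *dust*. Call a walk *cheap* if its length is at most $2^{m-m^{1/4}}$. The two lemmas give the following.

**Remark 2.3.**

- (a) A walk that moves all the dust has length at least $2^{m-2m^{1/3}}$.
- (b) The dust can be rearranged arbitrarily by a cheap walk.
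- (c) Suppose that, among the $k$ smallest discs, at most $(1-m^{-1/2})B$ are off peg $c$. Then these can be rearranged arbitrarily on the other $p-1$ pegs by a cheap walk.

## 3 Extending a prior technique

The next lemma adapts the halving argument of Szegedy and of Chen and Shen.

**Lemma 3.1.** *Suppose a walk of length at most $3F$ is divided into at most $2^j$ pieces, each using at most $p-2$ pegs. Then it moves $O((j+1)^2m^{p-4})$ discs.*

*Proof.* Let $a_r(j)$ be the largest number of discs moved by such a walk that uses at most $r$ pegs in total. By Lemma 2.1, both $a_r(0)$ and $a_{p-2}(j)$ are at most some $A=O(m^{p-4})$.

Split the walk into two halves of at most $2^{j-1}$ pieces each, moving the sets of discs $S_1$ and $S_2$. If $S_1\ne S_2$, assume by symmetry that the smallest disc $z$ of their symmetric difference lies in $S_1$. During the second half, $z$ stays on one of the $r$ pegs. The discs of $S_2\setminus S_1$ are larger than $z$, so they use at most $r-1$ pegs. Hence
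$$a_r(j)\le a_r(j-1)+a_{r-1}(j-1).$$
This gives $a_{p-1}(j)\le(j+1)A$, and then $a_p(j)\le(j+1)^2A$. ∎

It follows that moving many large discs forces almost all smaller discs onto a single peg.

**Lemma 3.2.** *Let $D$ be a set of at least $B/\log m$ non-dust discs, all of which move in a walk of length at most $3F$. Then there are a moment of the walk and a peg $c$ with the following property: at that moment, at most $(1+o(1))B$ of the non-dust discs smaller than all of $D$ are off $c$. If the moves of $D$ avoid some peg, then $c$ is that peg.*

*Proof.* By Lemma 3.1, applied to the moves of $D$, the $(D,p-2)$-cut has at least $2^{m^{2/5}}$ pieces. Some two consecutive pieces therefore form a subwalk of length less than $2^{m-2m^{1/3}}$. By Remark 2.3(a), a dust disc stays on some peg $c$ throughout this subwalk.

The moves of $D$ in the subwalk avoid $c$ and use at least $p-1$ pegs, so they use every other peg. Consequently, every disc that is smaller than all of $D$ and is off $c$ at the start of the subwalk must move during it. The non-dust discs that move use only $p-1$ pegs. By Lemma 2.1 there are at most $(m+O(1))^{p-3}/(p-3)!=(1+o(1))B$ of them. ∎

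We also need the cost of transferring a tower. For $p=4$ the next lemma follows from [2]. We prove it for all $p$ in Section 6, using only the lemmas above.

**Lemma 3.3.** *For fixed $p\ge4$, we have $T_p(n)=(1-O(1/m))F_p(n)$.*

**Corollary 3.4.** *For fixed $K$, a walk that moves all discs of depth at least $K$ has cost $\Omega(1)$.*

*Proof.* Assume that the cost is at most 3, and apply Lemma 3.2 to the $\lceil B/2\rceil$ largest of these discs. At the resulting moment, after a cheap rearrangement of the dust, at least $n-(K+2)B$ of the discs of depth at least $K$ lie on one peg. The largest of them moves either before or after this moment. By reflection, Lemma 3.3 and (1), the cost is at least $\frac12\varphi(K+2)-o(1)$. ∎

## 4 Short walks in Hanoi graphs

In this section we prove the upper bounds. Here only, we measure depth and mass in units of $(1-2m^{-1/2})B$ discs. Estimate (1) remains valid. Remark 2.3(c) now applies to sets of mass 1, with room for rounding errors of $O(1)$ discs, which we ignore. We identify a set of discs with its set of depths. We also omit factors $1+o(1)$ and the costs of $O(\log^2m)$ cheap walks.

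**Lemma 4.1.** *Let $a\ne b$. Suppose all discs deeper than $x+1$ are on $a$, and those in $(x,x+1]$ are on $a$ or $b$. Then all discs deeper than $x$ can be put on $b$ at cost $\varphi(x)$.*

*Proof.* Transfer the discs deeper than $x+1$ to a third peg. Move $(x,x+1]$ to $b$ cheaply, and then transfer the deeper discs to $b$. The cost is $2\varphi(x+1)=\varphi(x)$. ∎

**Lemma 4.2.** *Take any configuration, any peg $a$, and $0\le y\le\log^2m+1$. At cost $\varphi(y)+o(1)$, moving only discs deeper than $y$, we can put all discs deeper than $y$ on $a$, except for a subset of $(y,y+1]$ of mass at most $\kappa$.*

*Proof.* For $y\ge\log^2m$, Lemma 2.2 does this at cost $o(1)$. Otherwise choose a peg $a'\ne a$ that holds mass at most $\kappa$ of $(y,y+1]$. Recursively put the discs deeper than $y+1$ on $a'$, with exceptions of mass at most $\kappa$ in $(y+1,y+2]$.

Choose $z\in[y,y+1]$ so that $(y,z]$, together with the discs of $(z,y+1]$ that lie on $a'$, forms a set $X$ of mass $\kappa$. The discs deeper than $z$ that are off $a'$ have mass at most $(1-\kappa)+\kappa=1$. Move them cheaply to $a$. Then use Lemma 4.1 to put all discs deeper than $y+1$ on $a$.

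The remaining exceptions lie in $X$. The total cost is at most $\sum_{j\ge1}\varphi(y+j)+o(1)=\varphi(y)+o(1)$. ∎

*Proof of the upper bound in Theorem 1.2.* Let the target be peg 1, and put $t=1-\kappa^2$. Choose a peg $a$ that holds mass at least $t/p$ of $[0,t]$, and a peg $b\notin\{a,1\}$.

Apply Lemma 4.2 with $y=t$. The discs off $a$ now have mass at most $t(1-1/p)+\kappa=1$. Cheaply move those in $[0,t]$ to a peg other than $a$ and $b$, and the others to $b$. By Lemma 4.1, put all discs deeper than $t$ on $b$. Move $[0,t]$ cheaply to peg 1, and transfer the remaining discs there. By (2), the cost is $3\varphi(t)\le\frac32(1+\kappa^2)$. ∎

*Proof of the upper bound in Theorem 1.1.* Let $u,v$ be configurations, and put $t=1-\kappa$ and $x=t+1-2t/p$. Choose a peg $a$ holding mass at most $t/p$ of $[0,t]$ in $u$, and such a peg $b$ for $v$. Let $R$ consist of the discs of $[0,t]$ that are on $a$ in $u$ or on $b$ in $v$. Fix $c\notin\{a,b\}$.

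Starting from $u$, apply Lemma 4.2 with $y=t$. The discs off $a$ then have mass at most $t+\kappa=1$. Cheaply move those in $R\cup(t,x]$ to a peg other than $a$ and $c$, and the others to $c$. By Lemma 4.1, put all discs deeper than $x$ on $c$. The discs off $c$ are now exactly $R\cup(t,x]$, a set of mass at most 1.

Do the same from $v$, with $b$ in place of $a$. The two resulting configurations are joined by a cheap walk. Since $2-x\le\kappa+2/p\le1$, the total cost is
$$2\varphi(t)+2\varphi(x)\le(1+\kappa)+\tfrac12(1+\kappa+2/p)\le\tfrac32+\tfrac3p.\qquad∎$$

## 5 Large distances in Hanoi graphs

Fix a large constant $K$. Call a configuration *balanced* if, for every interval $J\subseteq[0,K]$, each peg holds mass $|J|/p+O(m^{-1/3})$ of the discs with depth in $J$. Call a pair of configurations *balanced* if each pair of pegs occurs with mass $|J|/p^2+O(m^{-1/3})$ in the same sense. Since $B\ge m$, Hoeffding's inequality and a union bound show that almost all configurations, and almost all pairs, are balanced.

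Throughout this section we consider a walk from $u$ to $v$ of cost at most 3.

### 5.1 Phases

The *top* discs are those of depth less than $K$. Take the cut of the walk with $D$ the set of top discs and $r=p-1$. Any two consecutive pieces move every disc of depth at least $K$. By Corollary 3.4, the number of pieces is bounded by a constant depending on $K$ and $p$.

Put $s=\lceil B/\log m\rceil$. If fewer than $s$ top discs move in a piece, *discard* those discs. Call each other piece a *phase*.

**Definition 5.1.** In a phase $P$, discard the $s$ largest top discs that move.

- The *height* of $P$ is the depth of the smallest of these $s$ discs.
- The *hidden peg* $h_P$ is the peg avoided by the top discs in $P$.
- Lemma 3.2, applied to the $s$ discs, supplies a *moment* of $P$. A disc is *hidden* in $P$ if it is on $h_P$ at that moment.
- The mass of the non-dust discs deeper than $x$ that are not hidden in $P$ is denoted $e_P(x)$.

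A top disc that is never discarded is *regular*. The discarded discs have total mass $O(1/\log m)$.

The *level* $\Lambda(P,P')$ between two phases is defined by letting $\varphi(\Lambda(P,P'))$ be the cost of the walk between their moments. Thus a smaller level means a larger cost. We define $\Lambda(u,P)$ and $\Lambda(P,v)$ in the same way, but add $\varphi(K-10)$ to the cost, so that these two levels are always at most $K-10$. The added terms change our final bounds by $2\varphi(K-10)$, which tends to zero as $K\to\infty$.

Since the number of phases is bounded, each argument below combines boundedly many inequalities. *We therefore omit additive $o(1)$ terms from inequalities between masses, depths, levels and costs, in hypotheses as well as in conclusions.* We have four basic facts.

- **(P1)** If $x$ is at least the height of $P$, then $e_P(x)\le1$.
- **(P2)** A regular disc moves only in phases whose height is less than its depth, and it never uses the hidden peg of such a phase.
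- **(P3)** If $h_P\ne h_{P'}$, then $\Lambda(P,P')\le x+e_P(x)+e_{P'}(x)$ for every $x\ge0$.
- **(P4)** The union of two consecutive stretches of levels $\Lambda_1,\Lambda_2$ has level at most $\frac12(\Lambda_1+\Lambda_2)-1$.

The first two follow from the construction. For (P3), take the dust together with the discs hidden in both phases. Up to two cheap rearrangements of the dust, the walk transfers these discs from $h_P$ to $h_{P'}$, so Lemma 3.3 and (1) apply. Fact (P4) follows from (2) and the convexity of $\varphi$.

**Lemma 5.2.** *Suppose a regular disc of depth $x$ is hidden in both $P$ and a later phase $P'$, and moves between them. Then*
$$\Lambda(P,P')\le x+\tfrac12\big(e_P(x)+e_{P'}(x)\big).$$

*Proof.* Let $Z$ and $Z'$ be the phases of its first and last moves between $P$ and $P'$, possibly equal. By (P2), both have height less than $x$, and $h_Z\ne h_P$ and $h_{Z'}\ne h_{P'}$. Hence $\Lambda(P,Z)\le x+1+e_P(x)$ and $\Lambda(Z',P')\le x+1+e_{P'}(x)$. Apply (P4). ∎

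### 5.2 The ends of the walk

Suppose that $u$ is balanced or perfect, and put $\varepsilon=\kappa$. If $u$ is perfect, we may take $\varepsilon=0$ instead. Everything in this subsection applies equally to $v$, with time reversed.

A phase is *admissible* unless $u$ is perfect and occupies its hidden peg. By (P2), the first move of a regular disc occurs in an admissible phase.

For admissible $P$, let $r(P)$ be the least depth of a regular disc that is hidden in $P$ but is not on $h_P$ in $u$. Put $r(P)=K$ if there is no such disc.

**Lemma 5.3.**

- (a) *Let $P$ be admissible, $y\le r(P)$, and $e_P(y)\le1$. Then $w=r(P)-y$ satisfies*
$$w\le1+\varepsilon,\qquad e_P(r(P))\le1-w+\varepsilon,\qquad e_P(y+1)\le1-w+2\varepsilon.$$
- (b) *If $Q$ is the first admissible phase of height at most $r$, where $r\le K$, then $r(Q)\ge r$.*
- (c) *Let $P$ be admissible and $r=r(P)<K$. Then the first admissible phase $Q$ of height at most $r$ exists and precedes $P$. If $h_Q=h_P$ and $e_P(r)\le1$, then $\Lambda(Q,P)\le r+1$.*

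*Proof.* (a) In any interval of depths below $r(P)$, at least a fraction $1/(1+\varepsilon)$ of the discs are not hidden in $P$. Thus $0\le e_P(r(P))\le1-w/(1+\varepsilon)$, which gives the first two inequalities. If $w\le1$, the third follows from the second. If $w>1$, then $e_P(y+1)\le1-1/(1+\varepsilon)\le\varepsilon\le1-w+2\varepsilon$.

(b) No regular disc of depth at most $r$ moves before $Q$.

(c) The disc that defines $r(P)$ moves before $P$, so $Q$ exists and precedes $P$. This disc moves onto $h_P$ in a phase $Z$ of height less than $r$, with $h_Z\ne h_P$. If $h_Q=h_P$, then $Z$ lies strictly between $Q$ and $P$. Both $\Lambda(Q,Z)$ and $\Lambda(Z,P)$ are then at most $r+2$, and (P4) applies. ∎

We call the phase $Q$ in (c) the *predecessor* of $P$. The next lemma shows that hiding almost all discs is nearly as costly from a balanced configuration as from a perfect one.

**Lemma 5.4.** *If $P$ is admissible and $e_P(y)\le1$, then $\Lambda(u,P)\le y+1+2\varepsilon$. If also $y\le r(P)$, then*
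$$\Lambda(u,P)\le y+1-\tfrac12e_P(y+1)+\tfrac52\varepsilon.$$

*Proof.* We use induction on the position of $P$ in the walk. Both claims are trivial for $y\ge K-10$. Otherwise $r=r(P)<K$ by Lemma 5.3(a), so $P$ has a predecessor $Q$. By induction, $\Lambda(u,Q)\le r+1+2\varepsilon$. This suffices if $r<y$.

Suppose that $w=r-y\ge0$. By (P3) if $h_Q\ne h_P$, and by Lemma 5.3(c) otherwise, we have $\Lambda(Q,P)\le r+1+e_P(r)$. Hence
$$\Lambda(u,P)\le r+\tfrac12e_P(r)+\varepsilon\le y+\tfrac12(1+w)+\tfrac32\varepsilon.$$
The two claims follow from $w\le1+\varepsilon$ and $w\le1+2\varepsilon-e_P(y+1)$, respectively. ∎

This is enough for Theorem 1.1 and Corollary 1.3. To obtain the constant $3/2$ in Theorem 1.2 we need a finer estimate.

**Lemma 5.5.** *Let $Q$ be admissible, and put $r'=r(Q)$.*

- (a) *If $e_Q(r')\le1$, then $\Lambda(u,Q)\le r'+\frac12e_Q(r'+1)+3\varepsilon$.*
- (b) *Suppose $Q$ is the first admissible phase of height at most $r$, where $r\le K$. If $P$ is a later phase with $h_P\ne h_Q$ and $e_P(r)\le1$, then*
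$$\Lambda(u,P)\le r+\tfrac12e_P(r+1)-\tfrac14e_P(r'+1)+3\varepsilon.$$

*Proof.* We use induction on the position of $Q$.

For (a), we may assume that $r'<K-10$. Let $Q'$ be the predecessor of $Q$. If $h_{Q'}\ne h_Q$, apply (b) to $Q'$ and $Q$, with $r'$ in place of $r$. Otherwise Lemmas 5.3(c) and 5.4 and (P4) give $\Lambda(u,Q)\le r'+\varepsilon$.

For (b), we may assume that $r<K-10$. Then $r\le r'<K$, so $Q$ has a predecessor $Q'$. Subtract $r$ from all depths and levels, so that $r$ becomes $0$ and $r'$ becomes $w=r'-r$. Lemma 5.3(a) gives
$$e_Q(1)\le1-w+2\varepsilon. \tag{3}$$

Let $g$ be the least depth, not below 1, of a regular disc hidden in both $Q$ and $P$. Such a disc exists, with $g\le3$, because $e_Q(1),e_P(1)\le1$. By the choice of $g$,
$$x-1\le e_Q(1)-e_Q(x)+e_P(1)-e_P(x)\qquad(1\le x\le g). \tag{4}$$

*Case 1: $g\le w+1$.* Use (a) and Lemma 5.2, then (4) with $x=g$, and finally (3):
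$$\begin{aligned}
\Lambda(u,Q)+\Lambda(Q,P)&\le w+g+e_Q(g)+\tfrac12e_P(g)+3\varepsilon\\
&\le w+1+e_Q(1)+e_P(1)-\tfrac12e_P(g)+3\varepsilon\\
&\le2+e_P(1)-\tfrac12e_P(w+1)+5\varepsilon.
\end{aligned}$$
The claim follows from (P4).

*Case 2: $g>w+1$.* Put $\Lambda_1=\Lambda(u,Q')$, $\Lambda_2=\Lambda(Q',Q)$, and $\Lambda_3=\Lambda(Q,P)$. We first show that
$$2\Lambda_1+\Lambda_2\le3(w+1)+e_Q(w+1)+5\varepsilon. \tag{5}$$
If $h_{Q'}=h_Q$, this follows from $\Lambda_1\le w+1+2\varepsilon$ and $\Lambda_2\le w+1$. Otherwise the second part of Lemma 5.4 and (P3) give
$$\Lambda_1\le w+1-\tfrac12e_{Q'}(w+1)+\tfrac52\varepsilon,\qquad\Lambda_2\le w+1+e_{Q'}(w+1)+e_Q(w+1),$$
and (5) follows again.

Next, (4) with $x=w+1$ and (P3) with $x=1$ give, together with (3),
$$e_Q(w+1)\le1-2w+e_P(1)-e_P(w+1)+2\varepsilon,\qquad\Lambda_3\le2-w+e_P(1)+2\varepsilon.$$
Write $\varphi(\Lambda_1)=2\varphi(\Lambda_1+1)$ and apply convexity to the resulting four terms. This yields
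$$\Lambda(u,P)\le\frac{2\Lambda_1+2+\Lambda_2+\Lambda_3}4-2\le\tfrac12e_P(1)-\tfrac14e_P(w+1)+\tfrac94\varepsilon.\qquad∎$$

### 5.3 The lower bounds

Put $\delta=(\log m)^{-1/2}$. Call a phase *high* if its height is at most $\delta$, and call a regular disc *large* if its depth is at most $\delta$. Large discs move only in high phases.

The discarded mass is $o(\delta)$. Hence a balanced configuration has large discs on every peg, and in a balanced pair every pair of pegs occurs among the large discs. Since $\delta=o(1)$, two high phases with different hidden pegs are separated by a stretch of level at most 2.

*Proof of the lower bound in Theorem 1.1.* Let $(u,v)$ be balanced, and let $X$ and $Y$ be the first and last high phases. We claim that $\Lambda(X,Y)\le1$.

If $h_X\ne h_Y$, take a large disc that starts on $h_X$ and ends on $h_Y$. It is hidden in both phases and moves between them, so Lemma 5.2 applies. If $h_X=h_Y$, take a large disc that starts on this peg and ends elsewhere. Its first move occurs in a high phase with a different hidden peg. That phase lies strictly between $X$ and $Y$, so (P4) applies.

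Lemma 5.4 bounds both $\Lambda(u,X)$ and $\Lambda(Y,v)$ by $1+2\kappa$. Letting $K\to\infty$, we find that the cost is at least
$$2\varphi(1+2\kappa)+\varphi(1)\ge\frac1{1+2\kappa}+\frac12=\frac32-\frac2{p+1}.\qquad∎$$

*Proof of the lower bound in Theorem 1.2.* Let $u$ be balanced, and let $v$ be perfect on peg 1. Let $X$ be the first high phase, and let $Y$ be the last high phase whose hidden peg is not 1. The phase $Y$ exists because some large disc must move onto peg 1.

There is a high phase $Z$ after $X$, and not after $Y$, with $h_Z\ne h_X$. If $h_X=1$, take $Z=Y$. Otherwise take a large disc that starts on $h_X$, and let $Z$ be the phase of its first move. Its last move is onto peg 1, so $Z$ is not after $Y$.

Thus $\Lambda(X,Y)\le2$. Apply Lemma 5.4 at both ends, with $\varepsilon=0$ at $v$. Letting $K\to\infty$, we find that the cost is at least
$$\varphi(1+2\kappa)+\varphi(2)+\varphi(1)\ge\frac54-\frac1{p+1}.$$

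It remains to prove the bound $\frac32-6\kappa$. If $h_X=h_Y$, then $Z$ lies strictly between $X$ and $Y$. In that case $\Lambda(X,Y)\le1$, and the cost is at least $\varphi(1+2\kappa)+2\varphi(1)\ge\frac32-\kappa$.

Suppose that $h_X\ne h_Y$, and take $\varepsilon=\kappa$ at both ends. Let $t=r(X)$, defined from the end $u$, and let $t'=r(Y)$, defined from the end $v$. The argument below is symmetric in the two ends, so assume that $t\le t'$. Lemma 5.5(b) at $u$, with $r=\delta$, and Lemma 5.5(a) at $v$ give
$$\Lambda(u,Y)\le\tfrac12e_Y(1)-\tfrac14e_Y(t+1)+3\kappa,\qquad\Lambda(Y,v)\le t'+\tfrac12e_Y(t'+1)+3\kappa.$$
We have $e_Y(t'+1)\le e_Y(t+1)$, and Lemma 5.3(a) gives $e_Y(1)\le1-t'+2\kappa$. Therefore
$$2\Lambda(u,Y)+\Lambda(Y,v)\le1+11\kappa.$$
By convexity and (2), the cost is at least
$$2\varphi(\Lambda(u,Y)+1)+\varphi(\Lambda(Y,v))\ge3\varphi\!\left(1+\tfrac{11}3\kappa\right)\ge\tfrac32-\tfrac{11}2\kappa.\qquad∎$$

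## 6 The transfer step

It remains to prove Lemma 3.3. We first establish an approximate recurrence. Put $E=2^{m-\frac14\log^2m}$.

**Lemma 6.1.** *For large $n$, at least one of the following holds:*

- (a) $T_p(n)\ge2T_p(n-k)+T_{p-1}(k)-E$ *for some* $0\le k\le n$;
- (b) $T_p(n)\ge T_p(n_1)+T_p(n_2)-E$ *for some* $n_1,n_2$ *with* $n_1+n_2\ge2n-\frac32B$.

*Proof.* Take a shortest walk between two perfect configurations. After reversing it if necessary, the part up to and including the first move of the largest disc has length at most $(T_p(n)+1)/2$. Call this part $W$, and say that it starts on peg 1. Every disc moves in $W$. Let $D$ consist of the $\lceil B/10\rceil$ largest discs.

*Case 1: the moves of $D$ use every peg.* Split $W$ just before the first move of a disc of $D$. By reflection, the first part has length at least $T_p(n_1)/2$, where $n_1=n-|D|$.

Apply Lemma 3.2 to $D$ in the second part. At some moment, after a cheap rearrangement of the dust, $n_2\ge n-|D|-(1+o(1))B$ discs outside $D$ lie on one peg $c$. At another moment of the second part, a disc of $D$ uses $c$, so these discs avoid $c$ and one other peg. By reflection, the stretch between these two moments has length at least $T_p(n_2)/2$ minus the length of a cheap walk. This proves (b).

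*Case 2: the moves of $D$ avoid a peg $c$.* Necessarily $c\ne1$. Among the $\lceil B\log^2m\rceil$ largest discs, let $M$ be the set of those outside $D$. Call the discs outside $D\cup M$ *low*; they include the dust.

Take the $(D\cup M,p-1)$-cut of $W$. Any two consecutive pieces move all low discs, so by Lemma 2.1 there are at most $2^{3\log^2m}$ pieces.

Call a piece *busy* if the $\lfloor|D|/2\rfloor$ smallest discs of $D$ all move in it. By Lemma 2.1 these discs then use every peg except $c$, so the moves of $M$ in that piece also avoid $c$. Hence the set $V_I$ of discs of $M$ that are off $c$ is constant during a busy piece $I$.

Suppose that the $j\ge\lfloor|D|/2\rfloor$ smallest discs of $D$ all move in $I$. Apply Lemma 3.2 to the $\lceil B/\log m\rceil$ largest of these $j$ discs. The discs of $D$ are never on $c$, so we obtain the following:

> (∗) At some moment of $I$, at most $(1+o(1))B-j$ non-dust discs outside $D$ are off $c$.

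For every busy piece this number is at most $0.96B$.

Moreover, in some piece the $\lfloor2|D|/3\rfloor$ smallest discs of $D$ all move. Otherwise one of them would be stationary in each piece, and the remaining discs of $D$ would use at most $p-2$ pegs in each piece. Lemma 3.1 would then allow only $O(m^{p-4}\log^4m)=o(B)$ of those remaining discs to move, although all of them do.

Choose a busy piece $I_0$ that minimizes $e=|V_{I_0}|$. By (∗), we have $e\le0.94B$. Put $k=|D|+e$. We now build two walks from disjoint sets of moves of $W$.

*The first walk* uses the $p-1$ pegs other than $c$. Its discs are $D$ and $e$ new smaller discs, all initially on peg 1. We process the pieces in order, keeping $D$ in its true position at the end of each piece.

- In a busy piece $I$, choose $e$ discs of $V_I$. Cheaply place the new discs in their positions, respecting the order of size. Then copy the moves of these discs and of $D$.
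- In any other piece, some disc $z$ among the $\lfloor|D|/2\rfloor$ smallest discs of $D$ is stationary. Move all discs smaller than $z$ onto its peg, and copy the moves of the discs larger than $z$. Then return the smaller discs of $D$ to their true positions. Each of the two rearrangements involves at most $e+|D|/2\le0.995B$ discs, so it is cheap.

This walk moves the largest disc, so its length is at least $T_{p-1}(k)/2$. From $W$ it uses only moves of $D$, and moves of $M$ in busy pieces.

*The second walk* uses all $p$ pegs and the $n-k$ discs outside $D\cup V_{I_0}$. It follows $W$ until $I_0$ begins, except that it omits the moves of $M$ in busy pieces. In each such piece, at the moment given by (∗), it instead performs three cheap steps:

1. Move the dust to $c$.
2. Rearrange the at most $0.96B$ discs that are off $c$, so that those of $M$ reach their positions at the end of the piece and the low ones return to where they were.
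3. Restore the dust.

When $I_0$ begins, all discs of $M$ that take part in this walk are on $c$. Move the low discs to $c$, which by Lemma 2.2 takes at most $2^{m-\frac12\log^2m}$ moves. The walk has now transferred $n-k$ discs from peg 1 to peg $c$, so its length is at least $T_p(n-k)$.

The moves that we added to the two walks number at most
$$5\cdot2^{3\log^2m}\cdot2^{m-m^{1/4}}+2^{m-\frac12\log^2m}=o(E).$$
Hence $|W|\ge T_p(n-k)+T_{p-1}(k)/2-o(E)$, which proves (a). ∎

We solve the recurrence by passing to convex conjugates, a device suggested by the function $\Psi$ of Bousch [2].

*Proof of Lemma 3.3.* For $\lambda>0$, put
$$g_p(\lambda)=\max_{n\ge0}\left(n-\frac{T_p(n)}\lambda\right),\qquad G_p(\lambda)=\max_{n\ge0}\left(n-\frac{F_p(n)}\lambda\right).$$
Then $g_p\ge G_p\ge0$ and $g_3=G_3$. The formula for $F_p$ and Pascal's identity give
$$G_p(\lambda)=\sum_{k\ge0}\binom{k+p-3}{p-3}\max\left\{0,\,1-\frac{2^k}\lambda\right\}=G_p(\lambda/2)+G_{p-1}(\lambda).$$

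Let $\lambda=2^j$ with $j$ large, and let $n$ attain the maximum in $g_p(\lambda)$. From $n\ge G_p(\lambda)$ we get $m\ge j-O(1)$. From $T_p(n)\le\lambda n$ and Lemma 2.1 we get $m\le j+O(\log m)$. Consequently $E/\lambda=O(j^{-2})$, and
$$g_{p-1}(\lambda)\ge G_{p-1}(\lambda)=(1+o(1))B.$$

In case (a) of Lemma 6.1 we obtain
$$g_p(\lambda)\le g_p(\lambda/2)+g_{p-1}(\lambda)+O(j^{-2}).$$
In case (b) we obtain the same inequality with $\frac34B$ in place of $g_{p-1}(\lambda)$, which is stronger. Thus $\Delta_p(j)=g_p(2^j)-G_p(2^j)$ satisfies
$$\Delta_p(j)\le\Delta_p(j-1)+\Delta_{p-1}(j)+O(j^{-2}),\qquad\Delta_3(j)=0.$$
Induction on $p$ gives $\Delta_p(j)=O(j^{p-4})$.

Finally, take any large $n$, and put $\lambda=2^m$ with $m=\nabla_pn$. This $n$ attains the maximum in $G_p(\lambda)$. Therefore
$$F_p(n)\ge T_p(n)\ge\lambda\big(n-g_p(\lambda)\big)=F_p(n)-2^m\Delta_p(m)=(1-O(1/m))F_p(n).\qquad∎$$

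This completes the proofs of Theorems 1.1 and 1.2.
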